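# Nonlinear stability of spiral waves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that spectrally stable Archimedean spiral waves of reaction–diffusion systems on the plane are nonlinearly stable. Perturbations need only be small in the supremum norm. The diffusion matrix may be rank-deficient, as in ion-channel models. The perturbed solution stays uniformly close to the spiral for all time, and it converges exponentially to a translated and rotated spiral on an expanding disc. The adjustment spreads at exactly the group velocity of the emitted wave train.

## 1. Introduction

We consider
$$u_t=D\Delta u+f(u),\qquad x\in\mathbb R^2,\quad u\in\mathbb R^N. \tag{1.1}$$
Here $f$ is smooth and $D=\operatorname{diag}(D_1,0)$, where $D_1$ is a positive diagonal matrix of size $N_1$ and $1\le N_1\le N$. Solutions are mild solutions with bounded continuous data.

### 1.1 Previous results

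Spectra of spiral waves are studied in order to predict their stability. Whether spectral stability implies nonlinear stability is recorded as an open problem in [4], and to my knowledge it has remained open, even for invertible $D$.

There are several obstacles. The essential spectrum touches the imaginary axis at infinitely many points, and three symmetry eigenvalues are embedded in it. The linearization is not sectorial, and its spectrum does not determine the growth of its semigroup [15, §3.8].

The closest results are the following.

* Sandstede and Scheel [15] developed the Fredholm and spectral theory of spirals for invertible $D$, together with robustness and far-field expansions.
* Dodson and Sandstede [7] showed that the essential spectrum changes discontinuously when a diffusion coefficient vanishes. They warned that this may affect stability in ion-channel models.
* Beyn and Lorenz [3] proved nonlinear stability of *localized* rotating patterns. Their assumptions exclude spirals that emit wave trains.
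* In *one* space dimension, Beck, Nguyen, Sandstede and Zumbrun [2] proved nonlinear stability of source defects, for invertible $D$ and localized perturbations. Avery, Carter and de Rijk [1] treated one-dimensional pushed pattern-forming fronts.
* For wave trains *without a core*, stability against bounded perturbations in one dimension is due to de Rijk [12], and to Alexopoulos and de Rijk [13] for the FitzHugh–Nagumo system. De Rijk and Sandstede [14] treated planar wave trains under perturbations that decay away from a line.

### 1.2 Hypotheses

Let $(r,\vartheta)$ be polar coordinates, let $e(x)=x/r$, and let $\|\cdot\|$ be the supremum norm. Fix $k>0$ and $\omega\ne0$. Let $p$ be a smooth, nonconstant, $2\pi$-periodic solution of
$$k^2Dp''+\omega p'+f(p)=0,$$
so that $p(kx_1-\omega t)$ is a wave train. Fix an integer $m\neq0$, whose modulus is the number of arms, and put $\Omega=\omega/m$ and $T=2\pi/|\Omega|$.

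**(H1) Archimedean spiral.** Equation (1.1) has a smooth solution $U(x,t)=u_*(r,\vartheta-\Omega t)$, bounded with all its derivatives in $(x,t)$. For some $\theta\in C^1$ and $\beta>1/2$,
$$|U(x,t)-p(\Theta(x)-\omega t)|+|\theta'(r)|\le Cr^{-\beta}\quad(r\ge1),\qquad \Theta=kr+\theta(r)+m\vartheta .$$

For $\sigma\in\mathcal B=[-k/2,k/2]\times\mathbb R$, define the Bloch operators
$$L(\sigma)=D\big[(k\partial_\xi+i\sigma_1)^2-\sigma_2^2\big]+\omega\partial_\xi+f'(p(\xi))$$
on $L^2(S^1)$, where $S^1=\mathbb R/2\pi\mathbb Z$. Their domain is $H^2$ in the diffusing components and $H^1$ in the others. They have compact resolvent.

**(H2) Stable, outgoing wave train.** The eigenvalue $0$ of $L(0)$ is algebraically simple. With this exception, all eigenvalues of all $L(\sigma)$, $\sigma\in\mathcal B$, have negative real part. The eigenvalue continuing $0$ satisfies
$$\lambda(\sigma)=-ic\sigma_1-d_\parallel\sigma_1^2-d_\perp\sigma_2^2+O(|\sigma|^3),\qquad c,\ d_\parallel,\ d_\perp>0 .$$
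The number $c$ is the group velocity.

**(H3) Damping of non-diffusing components.** Let $A^{22}(x,t)$ be the lower right block of $f'(U(x,t))$, of size $N-N_1$. The ODE $\dot y=A^{22}(x,t)y$ is exponentially stable, uniformly in $x$ and in the initial time.

**(H4) Stable point spectrum.** For some $\eta_0>0$, consider $L_*=D\Delta+\Omega\partial_\vartheta+f'(u_*)$ on its maximal domain in $L^2(e^{-2\eta_0r}dx)$. Every generalized eigenfunction with $\operatorname{Re}\lambda\ge0$ lies in
$$\mathcal N=\operatorname{span}\{\partial_\vartheta u_*,\ \partial_{x_1}u_*,\ \partial_{x_2}u_*\}.$$

Thus (H4) allows only the symmetry eigenvalues $0,\pm i\Omega$. For the nondegenerate spirals of [15], the far-field expansion proved there gives (H1) with $\beta=1$.

Hypothesis (H3) is empty if $D$ is invertible. For the two-component systems of [7] with constant $g_v=\bar g$, it says $\bar g<0$: the spectral cusps found there lie in the left half-plane. This holds in the Barkley and Karma models.

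### 1.3 The result

For $a=(a_0,a_1,a_2)\in\mathbb R^3$ put
$$U_a(x,t)=U\big(x+(a_1,a_2),\,t+a_0\big).$$
These are the translates and rotations of $U$. Let $X_\eta$ be the space of continuous $g$ with $e^{-\eta|x|}g(x)\to0$ at infinity, normed by $\|g\|_\eta=\|e^{-\eta|x|}g\|$. For $\eta>0$ it contains all bounded continuous functions.

**Theorem.** *Assume (H1)–(H4) and fix $c_1\in(0,c)$. There are $\eta,\varepsilon_*,C>0$ and a bounded linear surjection $\ell:X_\eta\to\mathbb R^3$ with the following property. Let $g$ be continuous with $\varepsilon:=\|g\|\le\varepsilon_*$. Then the solution of (1.1) with $u(\cdot,0)=U(\cdot,0)+g$ is global, and the following hold.*

*(a) (Stability.) $\|u(t)-U(t)\|\le C\varepsilon$ for all $t\ge0$.*

*(b) (Convergence.) There is $a\in\mathbb R^3$ with $|a-\ell(g)|\le C\varepsilon\|g\|_\eta$ such that, for all $x$ and all $t\ge0$,*
$$|u(x,t)-U_a(x,t)|\le C\|g\|_\eta\,e^{\eta(|x|-c_1t)} .$$

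*(c) (Uniform asymptotics.) There is a scalar function $\phi(x,t)$ with $|\phi|\le C\varepsilon$ such that, for all $x$ and all $t\ge0$,*
$$\big|u(x,t)-U_a\big(x,t-\phi(x,t)/\omega\big)\big|+|\nabla\phi(x,t)|\le C\varepsilon(1+t)^{-1/2}.$$

*(d) (Speed of adjustment.) For every $c_-<c$, we have $\sup_{|x|\le c_-t}|u-U_a|\to0$ as $t\to\infty$. If $g$ vanishes at infinity, then also $\sup_{|x|\ge c_+t}|u-U|\to0$ for every $c_+>c$.*

By (b), a perturbation supported in $|x|\ge R$ moves the spiral by only $O(\varepsilon e^{-\eta R})$. This justifies, for initial perturbations, the description of spirals by localized response functions [5].

As in [2, 3], existence and spectral stability are hypotheses. We do not verify them for a particular model.

### 1.4 Method

The proof couples two estimates. First, while $u-U$ is uniformly small, it converges exponentially in $X_\eta$ modulo symmetries (§4). Second, such convergence keeps $u-U$ uniformly small (§§5–7). This use of two norms goes back to Pego and Weinstein [11].

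For the second estimate we modulate the spiral by a phase $\phi$, using the classical expansion of [8, 10]. The use of a viscous Hamilton–Jacobi equation to control bounded perturbations is inspired by [12].

The new device is to let $\phi$ solve a scalar parabolic equation *exactly* on time intervals of a fixed large length $\tau$. At the end of each interval, $\phi$ jumps so as to absorb the neutral part of the remainder $w$. The jumps have size $\|w\|$ and vary on the length scale $\sqrt\tau$. They therefore produce a residual of size $\tau^{-3/2}\|w\|$, which contributes only $\tau^{-1/2}\|w\|$ over one interval. Hence $w$ contracts and the jumps are summable, and the maximum principle bounds $\phi$.

Since $\tau$ is fixed, the curved far field can be compared with plane waves by a finite-time estimate. No Green's function for the spiral is needed. Gaining a small factor from one long step is in the spirit of renormalization [6].

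## 2. Preliminaries

We modify $f$ outside a large ball so that it has compact support. This is harmless once (a) is proved. All solutions are then global, and
$$\|u(t)-\tilde u(t)\|\le Ce^{Ct}\|u(0)-\tilde u(0)\|. \tag{2.1}$$
Fix a smooth radial $\chi:\mathbb R^2\to[0,1]$ with $\chi=1$ on $|x|\le\frac12$ and $\chi=0$ on $|x|\ge1$. Write $\langle x\rangle=(1+|x|^2)^{1/2}$.

We use the standard interpolation inequalities on unit balls,
$$\|g\|_{C^i}\le C\|g\|_{C^0}^{1-i/n}\|g\|_{C^n}^{i/n},\qquad \|g\|_{C^n}\le C\big(\|g\|_{C^0}+\|\nabla^ng\|_{C^0}\big).$$
Mollify $\theta$, decrease $\beta$ slightly, and interpolate. We may then assume that $\gamma:=\beta-\frac12\in(0,\frac12)$ and that
$$U-p(\Theta-\omega t)\ \text{ and }\ \nabla\Theta-ke\ \text{ are }O(r^{-\beta})\text{ for }r\ge1,\text{ with all derivatives.} \tag{2.2}$$

**Finite-time estimates.** Let $A(x,t)$ be a continuous matrix function with $|A|\le\sup|f'|$. Let $S_A(t,s)$ be the solution operator of $v_t=D\Delta v+Av$, and put
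$$|g|_{x,\eta}=\sup_ye^{-\eta|x-y|}|g(y)|.$$
Let $\eta,\eta'\ge0$ with $\eta+\eta'\le1$. The heat kernel, Duhamel's formula and Gronwall's inequality give
$$|S_A(t,s)g|_{x,\eta}\le Ce^{C(t-s)}|g|_{x,\eta}, \tag{2.3}$$
$$|(S_A-S_B)(t,s)g|_{x,\eta+\eta'}\le Ce^{C(t-s)}\sup_{[s,t]}|A-B|_{x,\eta'}\;|g|_{x,\eta}. \tag{2.4}$$

Write $S$ for the operator with $A=f'(U)$. For $|x|\ge2$, put
$$\Theta_x(y)=\Theta(x)+ke(x)\cdot(y-x),$$
and write $S^x$ for the operator with the plane-wave coefficient $f'(p(\Theta_x(y)-\omega t))$. By (2.2), modulo $2\pi$,
$$|\Theta(y)-\Theta_x(y)|\le C|x|^{-\beta}\langle y-x\rangle^2\qquad(|y-x|\le|x|/2). \tag{2.5}$$
Hence (2.4) with $\eta=0$ and $\eta'=1$ gives
$$\big|[(S_A-S^x)(t,s)g](x)\big|\le Ce^{C(t-s)}\Big(|x|^{-\beta}+\sup_{[s,t]}\|A-f'(U)\|\Big)\|g\|. \tag{2.6}$$

**Partial smoothing.** Split $v=S_A(t,0)g$ into its diffusing part $v^1$ and non-diffusing part $v^2$. Let $Y(t,s)$ be the fundamental matrix of $\dot y=A^{22}y$. Then
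$$\begin{aligned}v^1(t)&=e^{tD_1\Delta}g^1+\int_0^te^{(t-s)D_1\Delta}(Av)^1(s)\,ds,\\ v^2(t)&=Y(t,0)g^2+\int_0^tY(t,s)A^{21}(s)v^1(s)\,ds .\end{aligned} \tag{2.7}$$
Let $E(t)$ be multiplication by $\operatorname{diag}(0,Y(t,0))$, and suppose $\nabla A$ is bounded. On bounded time intervals, the heat semigroup maps $L^2$ to $L^\infty$, and gains one derivative in $X_\eta$, with norm $O(t^{-1/2})$. This singularity is integrable. So for fixed $t>0$,
$$S_A(t,0)-E(t)\ \text{ is bounded from }L^2\text{ to }L^\infty\text{ and from }X_\eta\text{ to }C^1_{\rm loc}. \tag{2.8}$$
By (H3), $\|E(t)\|$ decays exponentially when $A=f'(U)$. Letting $r\to\infty$ shows the same for the plane-wave coefficients.

We also use the following standard fact.

**(F)** Let $\mathcal T(t)$ be a $C_0$-semigroup such that $\mathcal T(T)$ has essential spectral radius less than $1$. Then the spectral subspace of $\mathcal T(T)$ for $\{|z|\ge1\}$ is spanned by generalized eigenvectors of the generator with $\operatorname{Re}\lambda\ge0$.

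Indeed, this subspace is finite-dimensional and invariant under the semigroup, which therefore acts on it as a matrix exponential.

## 3. Plane waves over one long step

Put $\langle v,w\rangle=\frac1{2\pi}\int_0^{2\pi}v\cdot w\,d\xi$, without complex conjugation. Let $p^*$ span the kernel of the transpose of $L(0)$, normalized by $\langle p^*,p'\rangle=1$. For a unit vector $e$, let
$$\Gamma^e_\tau(z)=\frac1{4\pi\tau\sqrt{d_\parallel d_\perp}}\exp\Big(-\frac{(z\cdot e)^2}{4d_\parallel\tau}-\frac{(z\cdot e^\perp)^2}{4d_\perp\tau}\Big).$$

**Lemma 1.** *Let $A=f'(p(ke\cdot x+\alpha-\omega t))$ with $|e|=1$ and $\alpha\in\mathbb R$. As $\tau\to\infty$ in $T\mathbb N$,*
$$[S_A(\tau,0)g](x)=p'(ke\cdot x+\alpha)\int\Gamma^e_\tau(x-c\tau e-y)\,p^*(ke\cdot y+\alpha)\cdot g(y)\,dy+o(1)\|g\|,$$
*uniformly in $x,e,\alpha$ and bounded continuous $g$. Moreover, $\|S_A(t,s)g\|\le C\|g\|$ for all $t\ge s$.*

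*Proof.* The second claim follows from the first and (2.3), because a time shift only changes $\alpha$. For the first, a Euclidean motion reduces us to $e=(1,0)$ and $\alpha=0$. Put $M=S_A(T,0)$, $E=E(T)$ and $\tau=nT$.

*Step 1: Bloch fibres.* The Bloch transform
$$g(x)=\int_{\mathcal B}e^{i\sigma\cdot x}\check g(\sigma,kx_1)\,d\sigma$$
identifies $L^2(\mathbb R^2)$ with $L^2(\mathcal B;L^2(S^1))$. It turns $M$ into the family of time-$T$ maps $M(\sigma)$ of
$$v_t=D[(k\partial_\xi+i\sigma_1)^2-\sigma_2^2]v+f'(p(\xi-\omega t))v .$$
Since $\omega T\in2\pi\mathbb Z$, we have $M(\sigma)=e^{TL(\sigma)}$.

Formula (2.7) holds on each fibre. There, the free semigroup of the diffusing components maps $L^2$ to $H^1$ with norm $O(t^{-1/2})$ for $t\le T$. Its norm on $L^2$ is at most $e^{-d_0\sigma_2^2t}$, with $d_0>0$. It is norm continuous in $\sigma$ for each $t>0$. Consequently:

* $M(\sigma)-E$ is compact;
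* $M(\sigma)\to E$ in norm as $|\sigma_2|\to\infty$;
* $M(\sigma)$ is norm continuous in $\sigma$.

The spectral radius of $E$ is less than $1$. By (F) and (H2), so is that of $M(\sigma)$ for $\sigma\ne0$.

For small $\sigma$, let $\Pi(\sigma)=q(\sigma)\langle q^*(\sigma),\cdot\rangle$ be the spectral projection of $L(\sigma)$ for $\lambda(\sigma)$. Here $q,q^*$ are analytic with values in $H^1(S^1)$, and $q(0)=p'$, $q^*(0)=p^*$. By (F) applied on $\ker\Pi(0)$, and by continuity, $M(\sigma)(1-\Pi(\sigma))$ has spectral radius less than $1$ for $|\sigma|\le\sigma_0$, if $\sigma_0$ is small. We also require $\operatorname{Re}\lambda(\sigma)\le-|\sigma|^2/C$ there. Put $\chi_0(\sigma)=\chi(\sigma/\sigma_0)$.

Consider the operator $E$, the operators $M(\sigma)$ with $|\sigma|\ge\sigma_0/2$, and the operators $M(\sigma)(1-\Pi(\sigma))$ with $|\sigma|\le\sigma_0$. They form a norm-compact set, and each has spectral radius less than $1$. Their powers therefore decay at a uniform exponential rate. Thus, for some $\rho<1$,
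$$\|M(\sigma)^n(1-\chi_0\Pi(\sigma))\|\le C\rho^n\qquad(\sigma\in\mathcal B,\ n\ge0). \tag{3.1}$$

*Step 2: the critical part.* Let $P_n$ be the operator with fibres $\chi_0M(\sigma)^n\Pi(\sigma)$. Its integral kernel is
$$\mathcal K_\tau(x,y)=(2\pi)^{-2}\int e^{i\sigma\cdot(x-y)+\tau\lambda(\sigma)}\chi_0(\sigma)\,q(\sigma,kx_1)\,q^*(\sigma,ky_1)^{\mathsf T}d\sigma .$$
Integration by parts gives $\mathcal K_0=O(\langle x-y\rangle^{-4})$, so $P_0$ is bounded on $L^\infty$.

For $\tau>0$, substitute $\sigma=s/\sqrt\tau$ and $\zeta=(x-c\tau e-y)/\sqrt\tau$. By dominated convergence, the amplitude multiplying $e^{is\cdot\zeta}$ converges in $W^{4,1}(ds)$, uniformly in $x,y$, to
$$e^{-d_\parallel s_1^2-d_\perp s_2^2}\,p'(kx_1)p^*(ky_1)^{\mathsf T}.$$
Hence
$$\mathcal K_\tau(x,y)=\Gamma^e_\tau(x-c\tau e-y)\,p'(kx_1)p^*(ky_1)^{\mathsf T}+o(1)\,\tau^{-1}\langle\zeta\rangle^{-4}. \tag{3.2}$$

*Step 3: the rest.* Let $g\in L^2\cap L^\infty$ and $h=(1-P_0)g$. By (3.1), $\|M^jh\|_{L^2}\le C\rho^j\|g\|_{L^2}$. We have
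$$(M^n-P_n)g=M^nh=E^nh+\sum_{j=0}^{n-1}E^{n-1-j}(M-E)M^jh .$$
By (2.8), it follows that for some $\rho_1<1$,
$$\|(M^n-P_n)g\|\le C\rho_1^n\big(\|g\|+\|g\|_{L^2}\big).$$

Now let $g$ be bounded and continuous, and fix $x$. Split $g=g_1+g_2$ with $g_1(y)=\chi((y-x)/(\Lambda\tau))g(y)$, where $\Lambda$ is a large constant. Then $\|(M^n-P_n)g_1\|\le C\tau\rho_1^n\|g\|$. Both $M^ng_2(x)$ and $P_ng_2(x)$ are $o(1)\|g\|$, by (2.3) and (3.2) respectively. Thus $\|(M^n-P_n)g\|=o(1)\|g\|$, and (3.2) finishes the proof. ∎

## 4. The core

Put $M_*=S(T,0)$. Differentiating the family $U_a$ shows that $M_*$ is the identity on $\mathcal N$. This space has dimension three, because by (2.2)
$$a\cdot\partial_aU_a|_{a=0}=\big(ke\cdot(a_1,a_2)-\omega a_0\big)\,p'(\Theta-\omega t)+o(1)\qquad(r\to\infty).$$

**Lemma 2.** *There is $\eta\in(0,1)$ such that $M_*$ on $X_\eta$ has a spectral projection $Q$ with range $\mathcal N$, and $M_*(1-Q)$ has spectral radius less than $e^{-c_1\eta T}$.*

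*Proof.* Put $C_0=\|p'\|\|p^*\|$, and choose $K>0$ with $C_0e^{-cK}<e^{-c_1K}$. Let $\eta=K/\tau$ with $\tau\in T\mathbb N$ large. Below, $o(1)$ refers to $\tau\to\infty$.

Let $\|g\|_\eta\le1$ and $|x|\ge R/2\ge c\tau$. Split $e^{-\eta|x|}g=g_1+g_2$ with the cutoff used in Step 3 above. Then
$$|g_1(y)|\le e^{\eta(|y|-|x|)},\qquad\|g_1\|\le e^{K\Lambda}.$$
By (2.3), $[S(\tau,0)g_2](x)=o(1)$ if $\Lambda$ is a large constant. For $z=x-c\tau e(x)-y$ we have $|y|-|x|\le|z|-c\tau$. So (2.6) and Lemma 1 give
$$e^{-\eta|x|}\big|[S(\tau,0)g](x)\big|\le C_0e^{-cK}\int\Gamma_\tau^{e(x)}(z)e^{K|z|/\tau}dz+o(1)+C_\tau R^{-\beta}.$$
The integral tends to $1$. With $\chi_R=\chi(\cdot/R)$, write
$$S(\tau,0)=\big[(1-\chi_R)S(\tau,0)+\chi_RE(\tau)\big]+\chi_R\big(S(\tau,0)-E(\tau)\big).$$
Take $\tau$ large and then $R$ large. The bracket then has norm less than $e^{-c_1K}=e^{-c_1\eta\tau}$ on $X_\eta$. The last term is compact, by (2.8) and the Arzelà–Ascoli theorem. Hence the essential spectral radius of $M_*$ is less than $e^{-c_1\eta T}$. This holds along a sequence $\eta\to0$, and we take $\eta<\min(\eta_0,1)$ from that sequence.

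In the corotating frame, $S(t,0)$ is a $C_0$-semigroup on $X_\eta$. Its generator acts as $L_*$ and its time-$T$ map is $M_*$. Since $X_\eta\subset L^2(e^{-2\eta_0r}dx)$, (F) and (H4) show that the spectral subspace for $\{|z|\ge1\}$ is $\mathcal N$.

Fix one such exponent $\eta_1$. On $X_{\eta_1}$, all eigenvalues of $M_*$ other than $1$ have modulus at most some $\rho<1$. The same holds on $X_\eta\subset X_{\eta_1}$ for $\eta<\eta_1$. It remains to choose $\eta$ in the sequence with $\rho<e^{-c_1\eta T}$. ∎

Fix this $\eta$. Define $\ell:X_\eta\to\mathbb R^3$ by $Qg=\ell(g)\cdot\partial_aU_a(\cdot,0)|_{a=0}$.

**Proposition 3.** *There are $\delta_0,C>0$ with the following property. Let $1\le n\le\infty$, and let $u$ be a solution with $\|u(t)-U(t)\|\le\delta\le\delta_0$ for $0\le t\le nT$. Put $g=u(0)-U(0)$. Then there is $a\in\mathbb R^3$ with*
$$|a-\ell(g)|\le C\delta\|g\|_\eta,\qquad\|u(t)-U_a(t)\|_\eta\le Ce^{-c_1\eta t}\|g\|_\eta\quad(0\le t\le nT).$$

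*Proof.* Choose an equivalent norm $\|\cdot\|_*$ on $X_\eta$ in which $M_*(1-Q)$ has norm less than $\rho:=e^{-c_1\eta T}$. Define
$$a^0=0,\qquad v_j=u(jT)-U_{a^j}(0),\qquad a^{j+1}=a^j+\ell(v_j).$$
For $j<n$, the difference $u-U_{a^j}$ solves a linear equation on $[jT,(j+1)T]$ whose coefficient is $f'(U)+O(\delta+|a^j|)$. By Taylor's formula, in the supremum norm,
$$U_{a^{j+1}}(0)-U_{a^j}(0)=Qv_j+O\big((|a^j|+|a^{j+1}|)\|v_j\|_\eta\big).$$
Using (2.4) and $M_*Q=Q$, we obtain
$$\|v_{j+1}-M_*(1-Q)v_j\|_*\le C\big(\delta+|a^j|+|a^{j+1}|\big)\|v_j\|_* . \tag{4.1}$$
For small $\delta_0$, induction gives $\|v_j\|_*\le\rho^j\|g\|_*$ and $|a^{j+1}|\le C\|g\|_\eta\le C\delta$.

Let $a=a^n$, or $a=\lim a^j$ if $n=\infty$. Then $|a-a^j|\le C\rho^j\|g\|_\eta$. This gives the second estimate at the times $jT$, and (2.3) gives it in between. Finally, $\ell$ vanishes on the range of $M_*(1-Q)$. So (4.1) yields $|\ell(v_{j+1})|\le C\delta\rho^j\|g\|_\eta$, and summation gives the first estimate. ∎

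## 5. Modulated spirals

Put $L_0=L(0)$ and normalize $\langle p^*,q(\sigma)\rangle=1$. Then $q$ is even in $\sigma_2$, so $q(\sigma)=p'+i\sigma_1q_0+O(|\sigma|^2)$. The first-order terms of $L(\sigma)q=\lambda q$ give
$$L_0q_0+cp'+2kDp''=0, \tag{5.1}$$
and $q_0$ is real. Define
$$\begin{aligned}G_1&=Dp',&G_2&=cq_0+2kDq_0',\\ G_3&=Dp'',&G_4&=cq_0'+2kDq_0''+\tfrac12f''(p)(q_0,q_0),\end{aligned}$$
and put $h_j=\langle p^*,G_j\rangle$. By the Fredholm alternative there are periodic functions $q_j$ with
$$L_0q_j+G_j-h_jp'=0\qquad(1\le j\le4). \tag{5.2}$$
These functions are smooth, since $k,\omega\ne0$.

Let $q^{(2)}$ be the quadratic part of $q(\sigma)$. The second-order terms of $L(\sigma)q=\lambda q$ read
$$L_0q^{(2)}=|\sigma|^2G_1+\sigma_1^2G_2-(d_\parallel\sigma_1^2+d_\perp\sigma_2^2)p'.$$
Pairing with $p^*$ gives
$$h_1=d_\perp>0,\qquad h_1+h_2=d_\parallel>0. \tag{5.3}$$

Put $W(x,s)=U(x,-s/\omega)$. Then $\omega W_s+D\Delta W+f(W)=0$, and $W=p(\Theta+s)+O(r^{-\beta})$ with all derivatives. For a scalar function $\phi(x,t)$, put
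$$\xi=\Theta-\omega t+\phi,\qquad(I_1,I_2,I_3,I_4)=(\Delta\phi,\ \phi_{rr},\ |\nabla\phi|^2,\ \phi_r^2),$$
and define
$$u^\phi=W(x,\phi-\omega t)+(1-\chi(x/2))F,\qquad F=q_0(\xi)\phi_r+\sum_{j=1}^4q_j(\xi)I_j .$$
Note that $u^0=U$. The residual is $\mathcal R=-\partial_tu^\phi+D\Delta u^\phi+f(u^\phi)$.

**Lemma 4.** *Suppose that, on an open set where $r>2$, we have $|\nabla^i\phi|\le1$ for $1\le i\le4$ and*
$$\phi_t=-c\phi_r+\sum_{j=1}^4h_jI_j. \tag{5.4}$$
*Then $|\mathcal R|\le C\mathcal E$ on that set, where*
$$\mathcal E=r^{-\beta}(|\nabla\phi|+|\nabla^2\phi|)+|\nabla\phi|^3+|\nabla\phi||\nabla^2\phi|+|\nabla^2\phi|^2+|\nabla^3\phi|+|\nabla^4\phi| .$$

*Proof.* Write $\equiv$ for equality up to $O(\mathcal E)$, and evaluate all periodic profiles at $\xi$. The residual of $W(x,\phi-\omega t)$ is exactly
$$-W_s\phi_t+D\big(2\nabla W_s\cdot\nabla\phi+W_s\Delta\phi+W_{ss}|\nabla\phi|^2\big).$$
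By (2.2) and (5.4), this is
$$\equiv(cp'+2kDp'')\phi_r+G_1I_1+G_3I_3-p'\sum_jh_jI_j .$$

Differentiating directly and using (5.4), we find
$$\nabla I_j\equiv0,\quad\nabla^2I_j\equiv0,\quad\partial_tI_j\equiv0,\quad\nabla^2\phi_r\equiv0,\quad\partial_t\phi_r\equiv-c\phi_{rr}.$$
Also $\xi_t=\phi_t-\omega$, $\nabla\xi=ke+\nabla\phi+O(r^{-\beta})$ and $\Delta\xi=\Delta\phi+O(r^{-\beta})$. Let $F_\xi$ denote differentiation of the profiles $q_j$ only. Then
$$\begin{aligned}-\partial_tF&\equiv\omega F_\xi+cq_0\phi_{rr}+cq_0'\phi_r^2,\\ \Delta F&\equiv k^2F_{\xi\xi}+2kq_0'\phi_{rr}+2kq_0''\phi_r^2,\\ f(W+F)-f(W)&\equiv f'(p)F+\tfrac12f''(p)(q_0,q_0)\phi_r^2 .\end{aligned}$$
Combining these expressions gives
$$\mathcal R\equiv(L_0q_0+cp'+2kDp'')\phi_r+\sum_{j=1}^4(L_0q_j+G_j-h_jp')I_j .$$
The right side vanishes by (5.1) and (5.2). ∎

## 6. A phase equation with jumps

Put $b=c_1/4$, so that $4b<c$. We extend (5.4) to the whole plane using the cutoffs
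$$\kappa=1-\chi\Big(\frac{4x}{bt}\Big),\qquad V=\chi\Big(\frac{2x}{bt}\Big).$$
The extended equation is
$$\phi_t=\mathcal A\phi+H(\phi)-V\phi, \tag{6.1}$$
where
$$\mathcal A\phi=-c\kappa\phi_r+h_1\Delta\phi+h_2\kappa\phi_{rr},\qquad H(\phi)=h_3|\nabla\phi|^2+h_4\kappa\phi_r^2 .$$
It agrees with (5.4) for $|x|\ge bt/2$. By (5.3), $\mathcal A$ is uniformly elliptic. In Cartesian coordinates, the spatial derivatives of order $i$ of all coefficients are $O(t^{-i})$.

Define the weights
$$\mu_0=1,\qquad\mu_1=t^{-1/2},\qquad\mu_2=t^{-1},\qquad\mu_3=\mu_4=t^{-1-\gamma}.$$

**Lemma 5.** *Let $\tau\ge1$. Let $t_0$ be sufficiently large, depending on $\tau$, and let $\hat\varepsilon$ be sufficiently small. Put $t_j=t_0+j\tau$. Let $\psi_j\in C_b^\infty(\mathbb R^2)$, $j\ge1$, satisfy*
$$\|\nabla^i\psi_j\|\le\hat\varepsilon\,\tau^{-i/2}t_j^{-1-\gamma}\quad(0\le i\le4),\qquad\psi_j=0\ \text{ on }|x|\le b(t_j+\tau). \tag{6.2}$$
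*Let $\phi$ solve (6.1) on each interval $[t_j,t_{j+1})$, with $\phi(t_0)=0$ and $\phi(t_j)=\phi(t_j^-)+\psi_j$. Then $\phi$ exists for all $t\ge t_0$, and for $0\le i\le4$,*
$$\|\nabla^i\phi(t)\|\le C\hat\varepsilon\,\tau^{-3/2}\mu_i(t), \tag{6.3}$$
$$|\nabla^i\phi(x,t)|\le C\hat\varepsilon\,\tau^{-3/2}t^{-1-\gamma}\qquad(|x|\le bt). \tag{6.4}$$
*The constant $C$ is independent of $\tau$, $t_0$ and $\hat\varepsilon$.*

*Proof.* Put $\varepsilon'=\hat\varepsilon\tau^{-3/2}$ and assume $t_0\ge\tau$. By standard parabolic theory, $\phi$ exists in $C_b^\infty$ as long as its $C^1$ norm stays bounded. Suppose that
$$\|\nabla^i\phi(s)\|\le2K\varepsilon'\mu_i(s)\qquad(0\le i\le4,\ t_0\le s<t). \tag{6.5}$$
We show that the same bounds hold at time $t$, after any jump, with $K$ in place of $2K$. Since $\phi$ is right-continuous in $C_b^4$, this proves global existence and (6.3). The constant $K\ge1$ is fixed at the end, and the constants $C$ before that point do not depend on it.

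*Step 1: maximum principle.* Between jumps, $\mathcal M\phi=0$, where $\mathcal M$ is the linear operator
$$\mathcal M=\partial_t-\mathcal A-(h_3\nabla\phi+h_4\kappa\phi_re)\cdot\nabla+V .$$
Since $V\ge0$, for large $t_0$ we get
$$\|\phi\|\le\sum_{j\ge1}\|\psi_j\|\le\frac{\hat\varepsilon\,t_0^{-\gamma}}{\gamma\tau}\le\varepsilon'. \tag{6.6}$$

For $0<c_2<c$ and $\nu>0$, the function $Z=e^{\nu(\langle x\rangle-c_2t)}$ satisfies
$$\frac{\mathcal MZ}Z\ge V+\nu\Big(c\kappa\frac{|x|}{\langle x\rangle}-c_2-C\nu-\frac C{\langle x\rangle}-C|\nabla\phi|\Big). \tag{6.7}$$
We have $V=1$ for $|x|\le bt/4$ and $\kappa=1$ for $|x|\ge bt/4$. So $\mathcal MZ\ge0$ whenever $\nu$, $1/t$ and $\|\nabla\phi\|$ are small in terms of $c_2$.

Take $c_2=2b$ and fix such a $\nu$. Apply the comparison principle to the $\mathcal M$-evolution of each $\psi_j$. The support condition in (6.2) gives
$$|\phi(x,t)|\le e^{\nu(\langle x\rangle-bt)}\sum_{t_j\le t}\|\psi_j\|\,e^{-\nu b(\tau+t-t_j)} .$$
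Since $t/t_j\le\tau+t-t_j$, each summand is at most $C\hat\varepsilon\,t^{-1-\gamma}(\tau+t-t_j)^{-3/2}$. Hence
$$|\phi(x,t)|\le C\varepsilon'\,t^{-1-\gamma}e^{\nu(\langle x\rangle-bt)}. \tag{6.8}$$
The same bound holds at all earlier times. Interpolating between (6.8) and (6.5) near the support of $V$, we get
$$\|V\phi(s)\|_{C^3}\le CK\varepsilon'e^{-\nu bs/8}\qquad(t_0\le s<t). \tag{6.9}$$

*Step 2: linear smoothing.* Let $\Phi(t,s)$ be the solution operator of $v_t=\mathcal Av$. With $t$ fixed, put $\|v\|_{(j)}=\sum_{i\le j}t^{i/2}\|\nabla^iv\|$. We claim that
$$\|\Phi(t,s)v\|_{(j)}\le C\Big(\frac t{t-s}\Big)^{(j-l)/2}\|v\|_{(l)}\qquad(0\le l\le j\le4,\ \ t/2\le s<t). \tag{6.10}$$

We use Bernstein's method. Rescale space by $\sqrt t$ and time by $t$, and let $t'\in[0,1/2]$ be the elapsed rescaled time. The rescaled operator $\tilde{\mathcal A}$ has ellipticity constant $d=\min(d_\parallel,d_\perp)$. Its drift may be large, but all spatial derivatives of order at least one of its coefficients are bounded independently of $t$. Only these derivatives appear in commutators. So, by Young's inequality, the quantities $J_i=|\nabla^iv|^2$ of a solution satisfy
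$$(\partial_{t'}-\tilde{\mathcal A})J_i\le-dJ_{i+1}+C\sum_{i'\le i}J_{i'} .$$
Put $J=\sum_{i\le j}(d/4)^i(t')^{(i-l)_+}J_i$. The term produced by differentiating the weight of $J_i$ is absorbed by the negative term coming from $J_{i-1}$. Thus $(\partial_{t'}-\tilde{\mathcal A})J\le CJ$, and the maximum principle gives (6.10).

*Step 3: derivative bounds.* Let $s_0=\max(t_0,t/2)$ and $1\le i\le4$. Duhamel's formula reads
$$\phi(t)=\Phi(t,s_0)\phi(s_0)+\sum_{s_0<t_j\le t}\Phi(t,t_j)\psi_j+\int_{s_0}^t\Phi(t,s)\big(H(\phi)-V\phi\big)(s)\,ds .$$

The first term vanishes if $s_0=t_0$. Otherwise, by (6.6) and (6.10), its $i$-th derivatives are bounded by $C\varepsilon't^{-i/2}\le C\varepsilon'\mu_i$.

For the sum, use (6.10) with $j=i$, once with $l=0$ and once with $l=i$. This gives
$$\|\nabla^i\Phi(t,t_j)\psi_j\|\le C\hat\varepsilon\,t^{-1-\gamma}(\tau+t-t_j)^{-i/2}.$$
Summation over the jumps yields the bound
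$$C\hat\varepsilon\,t^{-1-\gamma}\times\begin{cases}\tau^{-1}t^{1/2},&i=1,\\ \tau^{-1}\log(2+t),&i=2,\\ \tau^{-3/2},&i=3,4.\end{cases}$$
This is at most $C\varepsilon'\mu_i$ if $t_0$ is large in terms of $\tau$.

For the integral, (6.5) and the product rule show that on $[s_0,t)$ the derivatives of $H(\phi)$ of orders $0,1,2,3$ are bounded by $C(K\varepsilon')^2$ times
$$t^{-1},\qquad t^{-3/2},\qquad t^{-3/2-\gamma},\qquad t^{-3/2-\gamma},$$
respectively. Together with (6.9), for large $t_0$ this gives
$$\|H(\phi)-V\phi\|_{(i-1)}\le C\big((K\varepsilon')^2+\varepsilon'\big)\,t^{i/2-1}\mu_i(t).$$
By (6.10) with $l=i-1$, the $i$-th derivatives of the integral are bounded by $C((K\varepsilon')^2+\varepsilon')\mu_i$.

Altogether,
$$\|\nabla^i\phi(t)\|\le C_*(1+K^2\varepsilon')\,\varepsilon'\mu_i(t),$$
where $C_*\ge1$ is independent of $K$, $\tau$ and $t_0$. Choose $K=2C_*$, and take $\hat\varepsilon$ so small that $K^2\varepsilon'\le1$. This proves (6.3).

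Finally, (6.4) follows by interpolation from (6.8) on $|x|\le bt+1$ and (6.3) with $i=4$. ∎

## 7. The far field

**Proposition 6.** *There is $C$ such that the following holds for all sufficiently small $\varepsilon$ and all $t_*\in(0,\infty]$. Let $u$ be a solution with*
$$\|u(0)-U(0)\|\le\varepsilon,\qquad\|u(t)-U(t)\|_\eta\le\varepsilon e^{-c_1\eta t}\quad(0\le t\le t_*). \tag{7.1}$$
*Then there is $\phi$ such that, for $0\le t\le t_*$,*
$$\|u(t)-u^\phi(t)\|\le C\varepsilon(1+t)^{-1-\gamma},\qquad\|\nabla^i\phi(t)\|\le C\varepsilon(1+t)^{-i/2}\quad(i=0,1,2).$$
*In particular, $\|u(t)-U(t)\|\le C\varepsilon$. The function $\phi$ vanishes up to a fixed time $t_0$. After that it is as in Lemma 5, with $\hat\varepsilon\le C\varepsilon$.*

*Proof.* We choose $\tau\in T\mathbb N$ large, then $t_0\in T\mathbb N$ large, and then $\varepsilon$ small. Within the proof, $C$ and $O(\cdot)$ are independent of all three. Constants $C_\tau$ may depend on $\tau$ only, and $o(1)$ tends to zero as $\tau\to\infty$, uniformly in everything else.

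Set $\phi=0$ for $t\le t_0$. On this interval the claims follow from (2.1). Put $w=u-u^\phi$ and $t_n=t_0+n\tau$. By (2.1), there is $\bar\varepsilon=C(t_0)\varepsilon\ge\varepsilon$ such that
$$\|w(t_n)\|\le\varepsilon_n:=\bar\varepsilon\,t_n^{-1-\gamma} \tag{7.2}$$
holds for $n=0$. Values at $t_n$ are taken after the jump. Since $t_0\ge\tau$, we have $\varepsilon_n\le4\varepsilon_{n+1}$.

Suppose that $\psi_1,\dots,\psi_n$ have been defined by the rule below, that (7.2) holds up to index $n$, and that $t_{n+1}\le t_*$. We prove (7.2) for $n+1$.

*Step 1: the next jump.* With $z=x-c\tau e(x)-y$, define
$$\psi_{n+1}(x)=\int_{|y|\ge bt_n}\Gamma^{e(x)}_\tau(z)\,\chi\Big(\frac z{b\tau}\Big)\,p^*(\Theta(y))\cdot w(y,t_n)\,dy, \tag{7.3}$$
and set $\psi_{n+1}(0)=0$.

If the integrand is nonzero, then $\big||x|-c\tau\big|\ge bt_n-b\tau$. For large $t_0$ this forces
$$|x|\ge bt_n+(c-b)\tau>b(t_{n+1}+\tau).$$
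In this region, $\nabla^ie=O(\tau^{-i})$ and $\nabla_x^i(z/\sqrt\tau)=O(\tau^{-i/2})$ for $i\ge1$. The kernel in (7.3) is $\tau^{-1}$ times a smooth function of $(e,z/\sqrt\tau)$. That function and its derivatives have Gaussian bounds independent of $\tau$. Therefore $\psi_{n+1}\in C_b^\infty$, and
$$\|\nabla^i\psi_{n+1}\|\le C\tau^{-i/2}\varepsilon_n\qquad(0\le i\le4). \tag{7.4}$$
So (6.2) holds with $\hat\varepsilon=C\bar\varepsilon$. Lemma 5, with all later jumps set to zero, applies up to and including time $t_{n+1}$.

*Step 2: the inner region.* Let $t_n\le t\le t_{n+1}$ and $|x|\le bt$. By (7.1) and (6.4), for large $t_0$,
$$|w|\le|u-U|+|u^\phi-U|\le\varepsilon e^{-3b\eta t}+C\tau^{-3/2}\varepsilon_n\le C\tau^{-3/2}\varepsilon_n. \tag{7.5}$$

*Step 3: the residual.* We claim that
$$\|\mathcal R(t)\|\le C\tau^{-3/2}\varepsilon_n\qquad(t_n<t<t_{n+1}). \tag{7.6}$$
For $|x|>bt$ this follows from Lemma 4 and (6.3). Indeed, $r^{-\beta}t^{-1/2}\le Ct^{-1-\gamma}$ there, and the nonlinear terms in $\mathcal E$ decay at least like $t^{-3/2}$.

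For $|x|\le bt$, use (6.1) to eliminate time derivatives of $\phi$. Since $u^0=U$ is an exact solution, $|\mathcal R|\le C\sum_{i\le4}|\nabla^i\phi|$. Now (6.4) gives (7.6).

*Step 4: evolution up to the jump.* On $(t_n,t_{n+1})$ we have
$$w_t=D\Delta w+Aw+\mathcal R,\qquad A=\int_0^1f'(u^\phi+sw)\,ds .$$
By (2.3) and (7.6),
$$\|w(t)\|\le C_\tau\varepsilon_n . \tag{7.7}$$
With (6.3), this gives $\|A-f'(U)\|\le C_\tau\bar\varepsilon$.

Fix $x$ with $|x|\ge bt_{n+1}$. Write $\simeq$ for equality up to an error bounded by
$$\big[o(1)+C_\tau(t_0^{-\beta}+\bar\varepsilon)\big]\,\varepsilon_n. \tag{7.8}$$
By (2.6), we may replace $S_A$ by $S^x$ in Duhamel's formula for $w(x,t_{n+1}^-)$, at the cost of such an error. By Lemma 1, $S^x$ is bounded independently of $\tau$. So the Duhamel integral of $\mathcal R$ is at most $C\tau\cdot\tau^{-3/2}\varepsilon_n$, which is again such an error.

Since $t_n\in T\mathbb N$, we have $S^x(t_{n+1},t_n)=S^x(\tau,0)$. Lemma 1 now gives
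$$w(x,t_{n+1}^-)\simeq p'(\Theta(x))\int\Gamma_\tau^{e(x)}(z)\,p^*(\Theta_x(y))\cdot w(y,t_n)\,dy .$$
Three changes turn this integral into (7.3):

* Inserting $\chi(z/(b\tau))$ costs $o(1)\varepsilon_n$.
* Removing the region $|y|<bt_n$ costs $C\tau^{-3/2}\varepsilon_n$, by (7.5).
* Replacing $\Theta_x$ by $\Theta$ costs $C_\tau t_0^{-\beta}\varepsilon_n$, by (2.5).

Hence
$$w(x,t_{n+1}^-)\simeq p'(\Theta(x))\,\psi_{n+1}(x). \tag{7.9}$$

*Step 5: cancellation at the jump.* Write $\psi=\psi_{n+1}$ and $\phi^-=\phi(t_{n+1}^-)$. By the definition of $u^\phi$, at time $t_{n+1}$,
$$u^{\phi^-+\psi}-u^{\phi^-}=W_s(x,-\omega t_{n+1})\psi+O\Big(\big(\|\phi^-\|_{C^2}+\|\psi\|\big)|\psi|+|\nabla\psi|+|\nabla^2\psi|\Big).$$
Recall that $\omega t_{n+1}\in2\pi\mathbb Z$. By (2.2), (6.3) and (7.4), the right side equals
$$p'(\Theta(x))\psi(x)+O\big(t_0^{-\beta}+\bar\varepsilon+\tau^{-1/2}\big)\varepsilon_n .$$
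The solution $u$ does not jump. Subtracting this from (7.9) therefore gives $w(x,t_{n+1})\simeq0$.

Together with (7.5), this bounds $\|w(t_{n+1})\|$ by an expression of the form (7.8). Choose $\tau$, then $t_0$, then $\varepsilon$, so that the bracket is at most $1/4$. These choices do not depend on $n$ or $t_*$. Then
$$\|w(t_{n+1})\|\le\varepsilon_n/4\le\varepsilon_{n+1},$$
which closes the induction.

Estimate (7.7) also holds on a final incomplete interval. The proposition follows from (7.7) and (6.3). ∎

## 8. Proof of the theorem

**Part (a).** We show by induction on $n$ that $\|u(t)-U(t)\|\le\delta_0$ on $[0,nT]$. For $n=1$ this follows from (2.1).

Suppose it holds for $n$. Proposition 3 gives $a=O(\varepsilon)$ with
$$\|u(t)-U_a(t)\|_\eta\le C\varepsilon e^{-c_1\eta t}\qquad(0\le t\le nT).$$
Also $\|u(0)-U_a(0)\|\le C\varepsilon$.

Apply the Euclidean motion that takes $U_a$ to $U$. It preserves (1.1) and changes $\|\cdot\|_\eta$ by a factor of at most $e^{\eta|a|}$. The transformed solution satisfies (7.1), with $C\varepsilon$ in place of $\varepsilon$ and $t_*=nT$. Proposition 6 gives $\|u(t)-U_a(t)\|\le C\varepsilon$ on $[0,nT]$.

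Since $\|U_a(t)-U(t)\|\le C|a|$, estimate (2.1) now yields
$$\|u(t)-U(t)\|\le C\varepsilon\qquad(0\le t\le(n+1)T),$$
with $C$ independent of $n$. If $C\varepsilon_*\le\delta_0$, the induction closes and (a) follows.

**Part (b).** Apply Proposition 3 with $n=\infty$ and $\delta=C\varepsilon$.

**Part (c).** Move $U_a$ to $U$ as above, and apply Proposition 6 with $t_*=\infty$. Then use
$$u^\phi(x,t)=U(x,t-\phi/\omega)+O(|\nabla\phi|+|\nabla^2\phi|).$$

**Part (d).** We stay in the moved coordinates. The limiting spiral is now $U$, and the original spiral is $U_{\tilde a}$ with $\tilde a=O(\varepsilon)$. Let $s$ be a large time. The jumps after time $s$ have total size at most $C\varepsilon s^{-\gamma}$.

For the inner statement, choose a positive $c_2\in(c_-,c)$. By (6.7) and the decay of $\nabla\phi$, the function $Z=e^{\nu(\langle x\rangle-c_2t)}$ is a supersolution for $t\ge s$, if $\nu$ is small and $s$ is large. Thus
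$$|\phi|\le C_sZ+C\varepsilon s^{-\gamma}\qquad(t\ge s).$$
Letting $t\to\infty$ and then $s\to\infty$ gives $\sup_{|x|\le c_-t}|\phi|\to0$. Part (c) gives the claim.

For the outer statement, suppose that $g$ vanishes at infinity. Put
$$\phi_\infty(x)=ke(x)\cdot(\tilde a_1,\tilde a_2)-\omega\tilde a_0 .$$
By (2.2), $U_{\tilde a}=p(\Theta-\omega t+\phi_\infty)+O(r^{-\beta})$. By (2.3), $u(x,s)-U_{\tilde a}(x,s)\to0$ as $|x|\to\infty$. So (c) gives, at time $s$ and for large $|x|$,
$$|p(\Theta-\omega s+\phi)-p(\Theta-\omega s+\phi_\infty)|\le C\varepsilon s^{-1/2}.$$

On the ray through such an $x$, and within a bounded distance of $x$, there is a point where $|p'(\Theta-\omega s)|=\|p'\|$. At that point $|\phi-\phi_\infty|\le C\varepsilon s^{-1/2}$, because both phases are $O(\varepsilon)$. The gradient bound in (c) transfers this estimate to $x$. Hence
$$|\phi(x,s)-\phi_\infty(x)|\le C\varepsilon s^{-1/2}\qquad(|x|\ge R(s)).$$

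Choose $c_3\in(c,c_+)$ and consider the region $|x|\ge c_3t$, $t\ge s$. Since $\phi_\infty$ depends only on the angle, $\mathcal M(\phi-\phi_\infty)=O(\varepsilon t^{-3/2})$ there between jumps. The function $\tilde Z=e^{-\nu(|x|-c_3t)}$ satisfies
$$\mathcal M\tilde Z\ge\nu\big(c_3-c-C\nu-C/|x|-C|\nabla\phi|\big)\tilde Z\ge0$$
in this region, for small $\nu$ and large $s$. It equals $1$ on the lateral boundary. The comparison principle gives
$$|\phi-\phi_\infty|\le C_s\tilde Z+C\varepsilon s^{-\gamma}.$$
Letting $t\to\infty$ and then $s\to\infty$, we get $\sup_{|x|\ge c_+t}|\phi-\phi_\infty|\to0$. With (c) and (2.2), this completes the proof. ∎

### Two remarks on sharpness

*Convergence to $U_a$ is in general not uniform on $\mathbb R^2$.* Compactly supported functions are dense in $X_\eta$, so some such $g$ has $\ell(g)\ne0$. By (b), small multiples of $g$ give a small $a\ne0$. At each time, $u-U$ vanishes at spatial infinity, while $\limsup_{|x|\to\infty}|U_a-U|\ge|a|/C$.

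*The conditions on transverse wavenumbers in (H2) cannot be dropped*, although the essential spectrum of $L_*$ does not detect them [15, §3.8]. Indeed, linearizing (a) shows that $S(t,0)$ is uniformly bounded in the supremum norm. By (2.6), so is the plane-wave evolution. Applying it to Bloch waves shows that no $L(\sigma)$ can have an eigenvalue with positive real part.

Hypotheses (H2) and (H4) are eigenvalue problems. Methods for computing spiral spectra in the exponentially weighted spaces of (H4) are given in [9].
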